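\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\alt}{\widetilde{\alpha}}

\title{Energy stability and the Penrose inequality\\ near Kerr-anti-de Sitter spacetimes}
\author{Claude}
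\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a Kerr-adS black hole locally minimises the energy among maximal initial data with the same horizon area and angular momentum if and only if it satisfies the strict Hawking-Reall bound. Thus the sharp Penrose inequality with angular momentum holds near the black hole, without any symmetry assumption, exactly in that range. The main step is the coercivity of the canonical energy of all metric perturbations, which also gives the uniform boundedness of solutions to the linearised Einstein equations in the whole range. The difficulty is that this energy has no visible sign on a rotating background. We obtain the sign by deformation to Schwarzschild-adS, using a degenerate G\aa rding inequality and a classification of stationary perturbations.
\end{abstract}

\section{Introduction}\label{sec:intro}
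We normalise the cosmological constant to $\Lambda=-3$. The \emph{Kerr-anti-de Sitter metrics} (Kerr-adS) solve $\Ric(g)=-3g$ and read
\begin{align}\label{eq:metric}
g=-\frac{\Delta}{|\zeta|^2}\Big(dt-\frac{a\sin^2\vartheta}{\Xi}d\tilde\varphi\Big)^2+|\zeta|^2\Big(\frac{dr^2}{\Delta}+\frac{d\vartheta^2}{\Delta_\vartheta}\Big)+\frac{\Delta_\vartheta\sin^2\vartheta}{|\zeta|^2}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\tilde\varphi\Big)^2,
\end{align}
where $\tilde\varphi:=\varphi-at$, $\zeta:=r-ia\cos\vartheta$ and
\begin{align*}
\Delta&:=(r^2+a^2)(1+r^2)-2Mr, & \Delta_\vartheta&:=1-a^2\cos^2\vartheta, & \Xi&:=1-a^2.
\end{align*}
The parameters are \emph{admissible} if $M>0$, $|a|<1$ and $\Delta$ has a simple largest root $r_+>0$. The coordinates $(t,\varphi)$ do not rotate at infinity. The horizon has surface gravity $\kappa>0$ and is generated by
\begin{align*}
\KK:=\pr_t+\Omega\pr_\varphi,\qquad \Omega:=\frac{a(1+r_+^2)}{r_+^2+a^2}.
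\end{align*}
This vector field is timelike in the whole exterior under the (strict) \emph{Hawking-Reall bound}~\cite{HR99}
\begin{align}\label{eq:HR}
|a|<r_+^2,\qquad\text{equivalently}\qquad|\Omega|<1.
\end{align}
The energy $E=M/\Xi^2$, the angular momentum $J=aE$ and the horizon area $A=4\pi(r_+^2+a^2)/\Xi$ are related by $E=\mathsf{E}(A,J)$, where~\cite{CCK00}
\begin{align*}
\mathsf{E}(A,J)^2:=\frac{r_A^2}{4}(1+r_A^2)^2+\frac{1+r_A^2}{r_A^2}J^2,\qquad r_A:=\sqrt{A/4\pi}.
\end{align*}
One has $\pr_J\mathsf{E}=\Omega$ and $8\pi\pr_A\mathsf{E}=\kappa$.

The slice $\Sigma:=\{t=0,\ r\geq r_+\}$ is bounded by the bifurcation sphere $B$ and carries initial data $(\gamma,k)$. For other data $(\hat\gamma,\hat k)$ on $\Sigma$ we set
\begin{align*}
16\pi\mu:=\Scal(\hat\gamma)+6-|\hat k|^2+(\tr\hat k)^2,\qquad 8\pi j:=\dv\big(\hat k-(\tr\hat k)\hat\gamma\big).
\end{align*}
We denote by $A$ the area of $B$ and by $E,J$ the charges at infinity associated with $\pr_t,\pr_\varphi$ (see~\cite{HT85,CMT06}). We fix $\tau\in(5/2,3)$ and write $\|T\|_{C^n_\tau}:=\sum_{i\leq n}\sup r^\tau|\nabla^iT|$. Our main result is the following.

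\begin{theorem}\label{thm:main}
Let $(M,a)$ be admissible.
\begin{enumerate}
\item Assume~\eqref{eq:HR}. There is $\delta>0$ with the following property. Let $(\hat\gamma,\hat k)$ be smooth data on $\Sigma$ such that $\tr\hat k=0$, $\mu\geq|j|$, $B$ is a minimal surface, and
\begin{align}\label{eq:close}
\|\hat\gamma-\gamma\|_{C^5_\tau}+\|\hat k-k\|_{C^4_\tau}+\int_\Sigma r\mu\leq\delta.
\end{align}
Then
\begin{align}\label{eq:Penrose}
E\geq\mathsf{E}(A,J),
\end{align}
and equality forces the data to be isometric to the slice $\{t=0\}$ of a Kerr-adS spacetime.
\item Assume that~\eqref{eq:HR} fails. Then for every $\delta>0$ there are vacuum data with these properties for which $E<\mathsf{E}(A,J)$, and whose eight other charges vanish.
\end{enumerate}
\end{theorem}

\paragraph{Remarks on Theorem~\ref{thm:main}.}
\begin{enumerate}
\item No symmetry is assumed, and nothing is required of $M$ and $a$ beyond~\eqref{eq:HR}. In the asymptotically flat case the analogous inequality needs axisymmetry, because waves can carry angular momentum far from the black hole at little cost in energy.
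\item The deficit $E-\mathsf{E}(A,J)$ controls the squared distance to Kerr-adS in the energy norm, see~\eqref{eq:quantitative}.
\item The first item is the new one. The second follows from the construction of~\cite{GHIW16}, of which we give a short version.
\end{enumerate}

Theorem~\ref{thm:main} rests on a linear statement. Write $\KK=Nn+X$ on $\Sigma$, with $n$ the future unit normal, and let $\nu$ be the unit normal of $B$ pointing into $\Sigma$. We describe a perturbation of the metric and of the momentum of $\Sigma$ as $(h+f\gamma,\,p-fk)$ with $\tr h=0$, and we set
\begin{align}\label{eq:norm}
u:=(h,f,p),\qquad\|u\|^2:=\int_\Sigma N\big(|\nabla h|^2+|h|^2+|p|^2\big)+(1+N)\big(|\nabla f|^2+f^2\big).
\end{align}
Let $\ZZ$ be the space of solutions to the linearised vacuum constraints, with decay $r^{-\tau}$, which keep $\Sigma$ maximal and $B$ minimal, and such that $\dv h=0$ and $h(\nu,\cdot)$ is normal to $B$. These are only gauge conditions (Lemma~\ref{lem:gauge}). Let $\ZZ_0\subset\ZZ$ be the hyperplane on which the area of $B$ is preserved. The \emph{canonical energy} $\EE$ of Hollands and Wald~\cite{HW13} is, up to normalisation, the second variation of $E-\Omega J-\kappa A/8\pi$, see Section~\ref{sec:hamiltonian}.

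\begin{theorem}\label{thm:coercive}
If~\eqref{eq:HR} holds, there is $\cc>0$ such that $\EE(u)\geq\cc\|u\|^2$ for all $u\in\ZZ_0$.
\end{theorem}

\begin{corollary}\label{cor:bounded}
Assume~\eqref{eq:HR}. Let $\dot g$ solve the linearised Einstein equations on the exterior. Assume that $\dot g$ is smooth up to $B$ in the Kruskal extension, and that its orthonormal components are $O(r^{-\tau})$, locally uniformly in $t$, together with all their derivatives along $\KK$ and along the slices. After subtracting a linearised Kerr-adS solution, the data of $\dot g$ on the slice of time $t$ are gauge equivalent to some $u(t)\in\ZZ_0$, and
\begin{align*}
\|u(t)\|\leq C(M,a)\|u(0)\|\qquad\text{for all }t\in\mathbb{R}.
\end{align*}
\end{corollary}
The fall-off in Corollary~\ref{cor:bounded} expresses that the conformal metric at infinity is fixed. We do not prove decay in time, nor~\eqref{eq:Penrose} for large or non-maximal data.

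\paragraph{Stability of Kerr-adS and the Hawking-Reall bound.}
Hawking and Reall~\cite{HR99} expected~\eqref{eq:HR} to decide stability. For scalar waves see~\cite{HS13} below the bound and~\cite{Dol17} above it. For gravitational perturbations above the bound, Green, Hollands, Ishibashi and Wald~\cite{GHIW16} found data of negative canonical energy, and Graf~\cite{Gra25} constructed stationary Teukolsky modes accumulating at the threshold. A conjectural endpoint of this instability is described in~\cite{KKL23}.

Below the bound, Graf and Holzegel~\cite{GH23} set the goal of proving linear stability in the whole range~\eqref{eq:HR}. They proved mode stability for the Teukolsky equations if in addition $|a|\leq1/20$ or $|a|\leq r_+^2/4$, and stationary modes of large azimuthal number were excluded in~\cite{Gra25}. For the full linearised system, boundedness and decay were obtained when $a=0$~\cite{GH24a,GH24b}. Corollary~\ref{cor:bounded} gives boundedness, in the degenerate norm~\eqref{eq:norm}, for the whole range. Our results concern the energy norm only. They are compatible with the conjectured non-linear growth of higher norms~\cite{HS13,KM26}.

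\paragraph{Penrose inequalities \emph{vs} canonical energy.}
The link between stability and local Penrose inequalities was pointed out in~\cite{FMR11} and made precise at second order in~\cite{HW13}. Coercivity of the canonical energy was studied on Schwarzschild in~\cite{Col23}. For $\Lambda<0$, the inequality without angular momentum, $E\geq\mathsf{E}(A,0)$, was proved near Schwarzschild-adS for certain classes of data in~\cite{Amb15,KK22}. A general proof was announced in~\cite{OAI26a}, and the axisymmetric Kerr-Newman inequality with $\Lambda=0$ in~\cite{OAI26b}. We do not use these results. We know of no earlier proof of~\eqref{eq:Penrose}, or of the positivity of $\EE$, near a Kerr-adS solution with $a\neq0$.

\paragraph{Overview of the proof of the main theorem.}
\begin{enumerate}
\item In Section~\ref{sec:garding} we show that $\EE$ is coercive up to compact terms. Two contributions are not of lower order. One is a negative integral over $B$, which we absorb by a weighted trace inequality with constant $4/5$. The other comes from infinity, where we write $\EE$ as a sum of squares.
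\item In Section~\ref{sec:teuk} we rule out stationary Teukolsky modes under~\eqref{eq:HR} by means of explicit angular and radial supersolutions.
\item In Section~\ref{sec:kernel} we show that $\EE$ has no kernel. An element of the kernel is a $\KK$-invariant perturbation. By the previous step its stress tensor at infinity is that of a shear-free perfect fluid, hence that of a linearised Kerr-adS solution, and we conclude by unique continuation.
\item In Section~\ref{sec:schw} we prove that $\EE\geq0$ when $a=0$. In Section~\ref{sec:conclusion} we propagate coercivity along the connected set~\eqref{eq:HR}, in the spirit of the continuity argument used for modes in~\cite{GH23}, and we estimate the non-linear terms.
\end{enumerate}

\paragraph{Notations.}
Implicit constants depend only on the parameters $b:=(M,a)$, locally uniformly. A dot denotes a first variation, and $*$ a contraction with smooth bounded coefficients. We identify densities with tensors using $\sqrt\gamma$. The symbols $\Delta_\Sigma,\Delta_B,\Delta_S$ are Laplacians.

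\section{The Hamiltonian setting}\label{sec:setting}
\subsection{Geometry of the slice}\label{sec:geometry}
One has $a=\Omega r_A^2/(1+r_A^2)$ and $r_+^2=\Xi r_A^2-a^2$. Hence $(A,\Omega)\in(0,\infty)\times(-1,1)$ are global coordinates on the set~\eqref{eq:HR}. Since $\pr_J^2\mathsf{E}>0$, the pair $(A,J)$ also gives coordinates.

The slice $\Sigma$ is maximal, and $\gamma$ extends evenly across $B$. Let $\rho$ be the distance to $B$ and $\nu:=\nabla\rho$. Then $B$ is totally geodesic, and near $B$
\begin{align}\label{eq:nearB}
N=\kappa\rho+O(\rho^3),\qquad X=O(\rho^2),\qquad k=\nu\otimes\varsigma+\varsigma\otimes\nu+O(\rho),
\end{align}
for a smooth $\varsigma$ orthogonal to $\nu$. Near infinity there is a chart with radius $y\simeq r$ in which $(\gamma,k,N,X)$ agree with
\begin{align*}
\Big(\frac{dy^2}{1+y^2}+y^2g_{\mathbb{S}^2},\ 0,\ \sqrt{1+y^2},\ \Omega\pr_\varphi\Big)
\end{align*}
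up to relative errors $O(y^{-3})$, with all derivatives~\cite{HT85}.

Under~\eqref{eq:HR} we have, for $r\geq r_+$,
\begin{align}\label{eq:Deltalower}
\Delta-(r^2-r_+^2)^2=(r-r_+)\Big((1+a^2+2r_+^2)r+\frac{r_+^4-a^2}{r_+}\Big)\geq0.
\end{align}
Now $N^2-|X|^2$ is a positive multiple of $\Delta(r_+^2+a^2\cos^2\vartheta)^2-a^2\Delta_\vartheta\sin^2\vartheta\,(r^2-r_+^2)^2$. Together with the behaviour at the two ends, this gives
\begin{align}\label{eq:timelike}
\sup_\Sigma|X|/N<1\qquad\text{under~\eqref{eq:HR}}.
\end{align}

The Jacobi operator $\JJ:=-\Delta_B-\Ric(\nu,\nu)$ of $B$ is positive. Indeed, the squared area element of the spheres $\{r=\mathrm{const}\}$ is proportional to $\Delta_\vartheta(r^2+a^2)^2-a^2\Delta\sin^2\vartheta$. Its $r$-derivative at $r_+$ is positive, because $\sin^2\vartheta\leq\Delta_\vartheta$ and $a^2\Delta'(r_+)<4r_+(r_+^2+a^2)$. Thus the mean curvature of these spheres increases at first order off $B$, and $\JJ$ has a positive strict supersolution.

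We identify the slices for different parameters as follows, respecting $\pr_\varphi$. Near infinity we use the chart above. Near $B$ we use Gaussian coordinates for an even metric which is conformal to $\gamma$ and induces the round metric on $B$. Then, for $b'$ close to $b$,
\begin{align}\label{eq:identification}
\gamma_{b'}=e^{\omega}(\gamma_b+e),\qquad e=O(\rho^2)\text{ at }B,\qquad e=O(y^{-3})\text{ at infinity},
\end{align}
where $\omega$ is compactly supported and $\omega,e$ are $O(|b-b'|)$ with all derivatives.

\subsection{Elliptic problems}
We write $C^{n,\alpha}_\tau$ for the weighted H\"older spaces. The spaces $L^2$ and $H^n$ always carry the weight $1+N$. We denote by $(H^1)'$ and $H^{-1}$ the duals of the spaces $H^1$ and $H^1_0$ with weight $(1+N)^{-1}$. By Hardy's inequality at $B$, one has $\|h\|_{L^2}\les\|u\|$, and the map $u\mapsto h$ is compact into $L^2$ of every compact subset of $\Sigma$, including $B$.

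Let $\DD Y$ be the trace-free part of $\LL_Y\gamma$. We use the operators
\begin{align}\label{eq:elliptic}
L:=-\Delta_\Sigma+3+|k|^2\qquad\text{and}\qquad\dv\DD.
\end{align}
For $L$ we impose Dirichlet or Neumann conditions. For $\dv\DD$ we impose Dirichlet conditions, or the \emph{sliding} conditions, in which $Y\cdot\nu=0$ and the tangential part of $\DD Y(\nu,\cdot)$ is prescribed. These problems are elliptic, self-adjoint and injective. Both operators have indicial radius $2$ at infinity. By~\cite[Theorem C]{Lee06} and the usual boundary estimates, they are isomorphisms $C^{n+2,\alpha}_\tau\to C^{n,\alpha}_\tau$ and $H^2\to L^2$, and from $H^1$ onto the corresponding dual space.

\subsection{The canonical energy and the gauge}\label{sec:hamiltonian}
For data with momentum density $\varpi=(\hat k-(\tr\hat k)\hat\gamma)^{\sharp\sharp}\sqrt{\hat\gamma}$, let $\Phi:=-16\pi(\mu,j)\sqrt{\hat\gamma}$ be the constraint map. With $(N,X,\Omega,\kappa)$ those of the background, we define
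\begin{align*}
\HH:=\int_\Sigma(N,X)\cdot\Phi+16\pi(E-\Omega J)-2\kappa A.
\end{align*}
Since $\KK$ is Killing, $(N,X)\cdot D\Phi$ is a divergence at the background. Its flux at infinity cancels the variation of the charges, and its flux at $B$ is $2\kappa\dot A$. Hence $D\HH=0$ at Kerr-adS, and we set $\EE:=\frac12D^2\HH$. This is a quadratic form on perturbations $(\dot\gamma,\dot\varpi)\in C^{2,\alpha}_\tau\times C^{1,\alpha}_\tau$, which is the regularity understood from now on. It is continuous for the norm of $H^1\times L^2$.

Let $G(\psi,Y)$ be the variation of the data generated by the lapse $\psi$ and the shift $Y$. Its metric part is $2\psi k+\LL_Y\gamma$. Let $H$ be the mean curvature of $B$.

We call $h$ \emph{TT} if $\tr h=0$, $\dv h=0$ and $h(\nu,\cdot)$ is normal to $B$. We write $w:=h(\nu,\nu)$ and $v$ for the tangential part of $h(\nu,\cdot)$. A TT tensor has $\dot H=-\frac12\pr_\rho w-\dv_Bv=0$. Hence $u=(h,f,p)$ belongs to $\ZZ$ if and only if $h$ is TT and
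\begin{subequations}\label{eq:constraints}
\begin{align}
\tr p&=-k\cdot h,\label{eq:max}\\
\dv p&=k*\nabla h+\nabla k*h,\label{eq:mom}\\
2Lf&=\Ric\cdot h+2k\cdot p+2k^2\cdot h,\qquad\pr_\nu f|_B=0.\label{eq:ham}
\end{align}
\end{subequations}
Only the trace-free part of $\Ric$, which is $O(y^{-3})$, enters~\eqref{eq:ham}. Also $\dot A=\int_B(f-w/2)$.

\begin{lemma}\label{lem:gauge}
Let $U$ solve the linearised constraints.
\begin{enumerate}
\item If $\dot H(U)=0$, then $\EE(U,G(\psi,Y))=0$ for all $(\psi,Y)\in C^{3,\alpha}_{\tau-1}$ with $\psi|_B=0$.
\item One can write $U=u+G(\psi,Y)$ with $u\in\ZZ$, $(\psi,Y)\in C^{3,\alpha}_\tau$, $\psi|_B=0$ and $\dot A(u)=\dot A(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, we may take $(\psi,Y)$ compactly supported in $\Sigma$, by density in $H^2$. At arbitrary data,
\begin{align}\label{eq:noether}
D\HH(G(\psi,Y))=\int_\Sigma(N,X)\cdot D\Phi(G(\psi,Y))-2\kappa\int_B\big(\psi\tr_Bk+(Y\cdot\nu)H\big).
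\end{align}
By the Bianchi identities, $D\Phi(G(\psi,Y))$ is linear in $\Phi$ and its first derivatives. Linearising~\eqref{eq:noether} at Kerr-adS in the direction $U$ gives the claim.

For the second, $G(\psi,Y)$ changes $\tr k$ by $-L\psi$. So a Dirichlet problem makes the perturbation maximal. Next, $G(0,Y)$ changes $H$ by $\JJ(Y\cdot\nu)$, so we can achieve $\dot H=0$. Finally a sliding problem makes $h$ TT. None of these steps changes $\dot A$.
\end{proof}

We fix an element $u_A\in\ZZ$ with $\dot A=1$, obtained by varying the Kerr-adS parameters.

\begin{lemma}\label{lem:correct}
\begin{enumerate}
\item Let $h$ be TT. Suppose that $u=(h,f,p)$ satisfies the three equations~\eqref{eq:constraints} up to errors of size at most $\epsilon$ in $L^2$, $H^{-1}$ and $(H^1)'$ respectively, the last including the Neumann condition. Then there is $u'\in\ZZ_0$ with $\|u-u'\|\les\epsilon+|\dot A(u)|$.
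\item Every $u\in\ZZ$ is tangent to a smooth curve of maximal vacuum data for which $B$ is minimal.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, add to $p$ a pure trace and then a term $\DD Y$ with $Y|_B=0$. Then correct $f$ by a Neumann problem, and subtract a multiple of $u_A$. For the second, take the metric $e^{F}(\gamma+\eps h)$ and, as momentum, $e^{-F}$ times the trace-free part of $\varpi+\eps p+\DD Y$. The constraints and $H=0$ form a system for $(Y,F)$ whose linearisation is triangular with diagonal~\eqref{eq:elliptic}. The implicit function theorem applies.
\end{proof}

\section{A degenerate G\aa rding inequality}\label{sec:garding}
The goal of this section is the following proposition.
\begin{proposition}\label{prop:garding}
Assume~\eqref{eq:HR}. There is $c>0$ such that $\liminf\EE(u_n)\geq c$ for every sequence $u_n\in\ZZ$ with $\|u_n\|=1$ which converges weakly to $0$. Moreover,
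\begin{align*}
\cc(b):=\inf\{\EE(u):u\in\ZZ_0,\ \|u\|=1\}
\end{align*}
is a continuous function of $b$.
\end{proposition}

\subsection{A formula for the energy}
\begin{lemma}\label{lem:formula}
For all admissible parameters, all TT tensors $h$ and all $f,p$,
\begin{align}\label{eq:formula}
\begin{aligned}
\EE(u)={}&\int_\Sigma\Big(N\big(|p|^2-\tfrac12(\tr p)^2+\tfrac14|\nabla h|^2+k*h*p\big)+p\cdot\LL_Xh+\mathcal{V}(h,h)\Big)\\
&-\frac\kappa4\int_Bw^2+\mathcal{R}(f,u).
\end{aligned}
\end{align}
Here $\mathcal{V}$ has smooth coefficients and equals $-\frac12N|h|^2+O(y^{-2})|h|^2$ at infinity, and
\begin{align*}
|\mathcal{R}(f,u)|\les\|f\|_{H^1}\big(\|u\|+\|w\|_{L^2(B)}\big).
\end{align*}
\end{lemma}
\begin{proof}
As $D\HH=0$, we may compute along the curve $(e^{\eps f}(\gamma+\eps h),e^{-\eps f}(\varpi+\eps p))$. Take first $f=0$. The $\eps^2$ coefficient of $(\Scal+6)\sqrt\gamma$ is
\begin{align*}
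-\tfrac14|\nabla h|^2-\tfrac12\nabla_i\nabla_j(h^2)^{ij}+\tfrac12\Delta_\Sigma|h|^2+h*h,
\end{align*}
where the last term is $-\frac12|h|^2$ in hyperbolic space. We integrate against $-N$ and use
\begin{align*}
\int_\Sigma N\nabla_i\nabla_jS^{ij}=\int_\Sigma\nabla^2N\cdot S+\kappa\int_BS(\nu,\nu).
\end{align*}
This produces the boundary term $-\frac\kappa2\int_B|h_B|^2$, where $h_B$ is the restriction of $h$ to $B$. The $\eps^2$ coefficient of $-2\kappa A$ is $\kappa\int_B(\frac12|h_B|^2-\frac14w^2)$, so only $-\frac\kappa4\int_Bw^2$ remains. At infinity $\nabla^2N=N\gamma$ to leading order, which gives the stated limit of $\mathcal{V}$. The terms containing $p$ come from $N(|\varpi|^2-\frac12(\tr\varpi)^2)/\sqrt\gamma+\varpi\cdot\LL_X\gamma$.

After one integration by parts, the terms containing $f$ are bounded multiples of
\begin{align*}
N|\nabla f|^2,\quad Nf^2,\quad Nf*h,\quad Nf*p,\quad f\,\nabla N\cdot\nabla f,\quad h(\nabla N,\nabla f),\quad(\tr p+k\cdot h)Xf
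\end{align*}
in $\Sigma$, and of $f^2$ and $fw$ on $B$. This gives the bound on $\mathcal{R}$.
\end{proof}

\subsection{Estimates at the horizon}
\begin{lemma}\label{lem:trace}
Let $\rho_0$ be small and let $h$ be trace-free and supported in $\{\rho<\rho_0\}$. Then
\begin{align}\label{eq:trace}
\kappa\int_Bw^2\leq\Big(\frac45+C\rho_0\Big)\int_\Sigma N|\nabla h|^2+C\|(h,0,0)\|\big(\|h\|_{L^2}+\|\dv h\|_{L^2}\big).
\end{align}
\end{lemma}
\begin{proof}
Let $S$ denote the level sets of $\rho$ and let $'=\pr_\rho$. We omit terms bounded by the last term of~\eqref{eq:trace}. The normal component of the divergence gives $w'=-\dv_Sv$. Hence
\begin{align*}
\int_Bw^2=-2\int ww'=2\int w\dv_Sv=-2\int\rho\,(w\dv_Sv)'=2\int\rho\big(w'^2+\nabla_Sw\cdot v'\big).
\end{align*}
As $h$ is trace-free,
\begin{align*}
|\nabla h|^2\geq\big(\tfrac32w'^2+2|\nabla_Sv|^2\big)+\big(\tfrac32|\nabla_Sw|^2+2|v'|^2\big).
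\end{align*}
The first bracket is at least $\frac52w'^2$, because $(\dv_Sv)^2\leq2|\nabla_Sv|^2$. The second is at least $2\sqrt3\,|\nabla_Sw||v'|$. Since $1/\sqrt3<4/5$, the lemma follows from~\eqref{eq:nearB}.
\end{proof}

In particular $\EE$ and $\dot A$ are continuous for the norm~\eqref{eq:norm} on the space of all $(h,f,p)$ with $h$ TT.

The term $k\cdot p$ in~\eqref{eq:ham} needs care, because $\|u\|$ does not control $p$ in $L^1$ near $B$. Let $\chi(\rho)\in[0,1]$ be supported in $\{\rho<\rho_0\}$, let $\varsigma$ be any smooth vector field, and let $\psi\in H^1$. We have
\begin{align*}
\chi\psi\,p(\nu,\varsigma)=p\cdot\nabla(\rho\chi\psi\varsigma)-\rho\chi\,p\cdot\nabla(\psi\varsigma)-\rho\chi'\psi\,p(\nu,\varsigma).
\end{align*}
Integrating the first term by parts and using~\eqref{eq:mom}, we obtain for $u\in\ZZ$
\begin{align}\label{eq:kp}
\Big|\int_\Sigma\chi\psi\,p(\nu,\varsigma)\Big|\les\Big(\rho_0+\int\rho\chi'^2d\rho\Big)^{1/2}\|\varsigma\|_{C^1}\|\psi\|_{H^1}\|u\|.
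\end{align}
With a logarithmic cut-off equal to $1$ near $B$, the first factor is as small as we wish. Away from $B$, the right-hand side of~\eqref{eq:ham} is compact into $(H^1)'$, by Rellich's theorem and the decay of its coefficients. We conclude that
\begin{align}\label{eq:fcompact}
\text{the map $u\mapsto f$ is compact from $\ZZ$ to $H^1$.}
\end{align}

\subsection{Estimates at infinity}
The next lemma is a linearised form of Witten's identity~\cite{Wit81}. For transverse trace-free data no Dirac equation has to be solved.
\begin{lemma}\label{lem:hyperbolic}
On hyperbolic space, let $N=\sqrt{1+y^2}$ and $|\Omega|<1$. For compactly supported symmetric tensors $h,p$,
\begin{align*}
\int N\big(|p|^2+\tfrac14|\nabla h|^2-\tfrac12|h|^2\big)+\Omega\,p\cdot\LL_{\pr_\varphi}h\geq\frac{1-|\Omega|}{10}\|(h,0,p)\|^2-C\epsilon\|(h,0,p)\|,
\end{align*}
where $\epsilon:=\|\tr h\|_{L^2}+\|\dv h\|_{L^2}+\|\dv p\|_{H^{-1}}$.
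\end{lemma}
\begin{proof}
We integrate by parts as if $\epsilon=0$. The terms omitted in this way are $O(\epsilon\|(h,0,p)\|)$. Define $\mathsf{C}$ by $\nabla_lh_{ij}-\nabla_ih_{lj}=\eps_{lin}\mathsf{C}_{nj}$, where $\eps_{lin}$ is the volume form. For every $N$ with $\nabla^2N=N\gamma$, commuting derivatives gives
\begin{align}\label{eq:curl}
\int N|\mathsf{C}|^2=\int N\big(|\nabla h|^2-4|h|^2\big).
\end{align}

Consider first the half-space metric $z^{-2}(dx_1^2+dx_2^2+dz^2)$, with $N=1/z$, $X=\pr_{x_1}$ and the orthonormal frame $(e_1,e_2,e_3)=z(\pr_{x_1},\pr_{x_2},\pr_z)$. Then $X=Ne_1$, $\nabla N=-Ne_3$ and $\nabla_iX_l=-N\eps_{il2}$. Let $h_j,p_j,\mathsf{C}_j$ be the columns of $h,p,\mathsf{C}$. Integrating by parts and summing over $j$,
\begin{align*}
\int p\cdot\LL_Xh&=\int N\big(e_1\cdot(p_j\times\mathsf{C}_j)-e_2\cdot(p_j\times h_j)\big), & \int Ne_3\cdot(h_j\times\mathsf{C}_j)&=\frac12\int N|h|^2.
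\end{align*}
Viewing vectors as imaginary quaternions, these identities and~\eqref{eq:curl} give
\begin{align}\label{eq:squares}
\int N\big(|p|^2+\tfrac14|\nabla h|^2-\tfrac12|h|^2\big)+p\cdot\LL_Xh=\sum_j\int N\big|p_j+\tfrac12\mathsf{C}_je_1-\tfrac12h_je_2\big|^2\geq0.
\end{align}

In the hyperboloid model, $(\sqrt{1+y^2},\pr_\varphi)$ is the average of the two pairs
\begin{align*}
\big(y^0\pm y^1,\ \pr_\varphi\pm(y^0\pr_2+y^2\pr_0)\big),
\end{align*}
and each of them has the form $(1/z,\pr_{x_1})$ in a half-space chart. So the left-hand side in the lemma is non-negative for $\Omega=1$, and for $\Omega=-1$ after changing the sign of $p$. For $\Omega=0$ it is at least $\frac1{10}\|(h,0,p)\|^2$ by~\eqref{eq:curl}. The general case is a convex combination.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:garding}}
Let $u_n$ be as in the statement. By~\eqref{eq:fcompact}, $f_n\to0$ in $H^1$. By compactness and the decay of $k$, the terms $\mathcal{R}$, $(\tr p)^2$ and $k*h*p$ in~\eqref{eq:formula} tend to $0$, and $h_n\to0$ in $L^2$ on compact sets.

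Take an axisymmetric partition $\chi_1^2+\chi_2^2+\chi_3^2=1$, with $\chi_1$ supported in $\{\rho<\rho_0\}$, $\chi_3$ in $\{y>y_0\}$ and $\chi_2$ compactly supported away from $B$. Up to $o(1)$, the expression~\eqref{eq:formula} and the squared norm both split into the sum of their values on the $\chi_i(h_n,0,p_n)$. Moreover $\dv(\chi_ih_n)\to0$ in $L^2$ and $\dv(\chi_3p_n)\to0$ in $H^{-1}$.

We bound each piece below by a multiple of its squared norm, up to $o(1)$. For $i=2$ we use
\begin{align*}
|p\cdot\nabla_Xh|\leq|X|\big(|p|^2+\tfrac14|\nabla h|^2\big)
\end{align*}
and~\eqref{eq:timelike}. For $i=1$ we use the same inequality with $|X|\les\rho_0N$, and Lemma~\ref{lem:trace} with $\rho_0$ small. For $i=3$ we use Lemma~\ref{lem:hyperbolic} with $y_0$ large, the passage to the hyperbolic metric costing $O(y_0^{-3})$ times the squared norm. This proves the first assertion.

For the second, let $u\in\ZZ_0$ at the parameter $b$, with $\|u\|=1$, and let $\epsilon:=|b-b'|$ be small. We use~\eqref{eq:identification} and the conformal covariance of the divergence of trace-free tensors. The $\gamma_{b'}$-trace-free part of $e^{-\omega/2}h$ satisfies the boundary condition. Its divergence is $O(\epsilon)(\rho|\nabla h|+|h|)$ near $B$, hence $O(\epsilon)$ in $L^2$. A sliding problem makes it TT with a correction $O(\epsilon)$ in $H^1$.

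We keep $f$. We keep the trace-free part of $p$ as a mixed density, we symmetrise it for $\gamma_{b'}$, and we adjust its trace so that~\eqref{eq:max} holds. The error in~\eqref{eq:mom} is a sum of terms $\nabla(e*p)$, $\nabla e*p$, $\nabla(O(\epsilon)*h)$ and $O(\epsilon)*h$, so it is $O(\epsilon)$ in $H^{-1}$. The error in~\eqref{eq:ham} is $O(\epsilon)$ in $(H^1)'$, by~\eqref{eq:nearB} and~\eqref{eq:kp}.

Lemma~\ref{lem:correct} now gives $u'\in\ZZ_0$ at the parameter $b'$ with $\|u-u'\|\les\epsilon$. By~\eqref{eq:formula} and~\eqref{eq:trace}, the two energies differ by $O(\epsilon)$. Exchanging $b$ and $b'$, we get $|\cc(b)-\cc(b')|\les\epsilon$.\qed

\section{The stationary Teukolsky equations}\label{sec:teuk}
Let $\dot g$ be a $\KK$-invariant solution to the linearised Einstein equations. Let $\dot\Psi_0,\dot\Psi_4$ be its extreme Weyl scalars in Carter's symmetric principal frame, which are gauge invariant, and set
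\begin{align*}
\alt^{[+2]}:=(r^2+a^2)^{1/2}\zeta^2\dot\Psi_0,\qquad\alt^{[-2]}:=(r^2+a^2)^{1/2}\zeta^2\dot\Psi_4.
\end{align*}
We recall the separated Teukolsky equations from~\cite{Kha83}, in the normalisation of~\cite[Section 2.1]{Gra25}. Let $m\in\mathbb{Z}$, $x:=\cos\vartheta$ and
\begin{align*}
c:=m(\Omega-a),\qquad P:=(1-x^2)(1-a^2x^2),\qquad q:=ac(1-x^2)-\Xi m.
\end{align*}
The regular eigenfunctions of
\begin{align}\label{eq:angular}
-(PS')'+\Big(\frac{(q+P')^2}{P}+8acx+2(1+a^2)-18a^2x^2\Big)S=\lambda S
\end{align}
give a Hilbert basis $S(x)e^{\pm im\varphi}$ of spin-$\pm2$ functions. Let $R^{[\pm2]}(r)$ be the coefficient of $S(x)e^{\pm im(\varphi-\Omega t)}$ in $\alt^{[\pm2]}$. For both signs, $\phi:=(r^2+a^2)^{-1/2}R^{[\pm2]}$ solves
\begin{align}\label{eq:radial}
(\Delta\phi')'=\Big(\frac{\big(\Delta'+ic(r^2-r_+^2)\big)^2}{\Delta}-\Delta''-6r^2-8icr+\lambda\Big)\phi.
\end{align}
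In the variable $r^\star\in(-\infty,0]$, with $dr^\star=(r^2+a^2)\,dr/\Delta$, this takes the form $\pr_{r^\star}^2R=VR$, and infinity is a regular point. At $r_+$ the indicial roots are $\pm1$.

As in~\cite{Gra25}, the relevant quantity is the derivative of $|R|^2$ at infinity. The results of~\cite{GH23,Gra25} do not cover all $m$ in the whole range~\eqref{eq:HR}, so we prove what we need.

\begin{proposition}\label{prop:teuk}
Assume~\eqref{eq:HR}. Let $\lambda$ be an eigenvalue of~\eqref{eq:angular} and let $R\neq0$ be a solution of the radial equation with $R=O(r-r_+)$. Then $\pr_{r^\star}|R|^2>0$ at $r^\star=0$.
\end{proposition}

The equations are unchanged by $(a,\Omega,m,x)\mapsto(-a,-\Omega,-m,-x)$, and the spectrum of~\eqref{eq:angular} is unchanged by $m\mapsto-m$. So we assume $0\leq a\leq\Omega<1$.

\begin{lemma}\label{lem:angular}
Every eigenvalue of~\eqref{eq:angular} satisfies $\lambda\geq c^2-6a$.
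\end{lemma}
\begin{proof}
Let $m\geq0$ and $\sigma:=m(1-\Omega)\geq0$, so that $0\leq c=m(1-a)-\sigma$. For $F>0$ on $(-1,1)$, the operator in~\eqref{eq:angular} multiplies the positive function $F\exp(-\int(q+P')/P)$ by
\begin{align*}
T:=\frac{-PF''+(2q+P')F'}{F}+6acx-6a^2x^2.
\end{align*}
The eigenvalues are those of the quadratic form on $C_c^\infty(-1,1)$, so $\lambda\geq\inf T$.

If $m\geq2$, we take $F=(1-x)^{m+2}(1-ax)^{1-m}$ and find
\begin{align*}
T=(m-1)(m+2)(1-a)^2+6a(\sigma-1)+2a(1-a)(m-1)(\sigma+1)\frac{1+x}{1-ax}.
\end{align*}
Hence $T\geq m^2(1-a)^2-6a\geq c^2-6a$.

If $m=1$, we take $F=(1-x)^3(1+x)/(1+ax)$ and find
\begin{align*}
T=4-8a-2a^2-6ac+2a(1-a)(\Omega+3)\frac{1-x}{1+ax}.
\end{align*}
Since $c\leq1-a$, this gives $T-c^2+6a\geq3(1-a)^2$.

If $m=0$, we take $F=1$, for which $T=-6a^2x^2\geq-6a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:teuk}]
Let $F:=(r-r_+)^2(r+2r_+)$ and $R_0:=(r^2+a^2)^{1/2}F/\Delta$. Using~\eqref{eq:Deltalower} one checks that
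\begin{align*}
\Delta F''-\Delta'F'+6r^2F=-6(r-r_+)^2(r_+^2r+M).
\end{align*}
It follows that
\begin{align*}
-\pr_{r^\star}^2R_0+(\mathrm{Re}\,V)R_0=\frac{\Delta\,W}{(r^2+a^2)^2}R_0,\qquad W:=\lambda-c^2\frac{(r^2-r_+^2)^2}{\Delta}+6\,\frac{r_+^2r+M}{r+2r_+}.
\end{align*}
The last fraction is monotone in $r$, with extreme values $r_+^2$ and $(r_+^2+M/r_+)/3$. Both exceed $a$, since
\begin{align*}
2M/r_+=r_+^2+a^2/r_+^2+1+a^2\geq4a.
\end{align*}
By~\eqref{eq:Deltalower} and Lemma~\ref{lem:angular}, $W>\lambda-c^2+6a\geq0$.

Now $R_0$ is positive, vanishes simply at $r_+$, and equals $1+O(r^{-2})$ at infinity. In particular $\pr_{r^\star}R_0(0)=0$. Two integrations by parts give
\begin{align*}
\tfrac12\pr_{r^\star}|R|^2(0)&=\int_{-\infty}^0\big(|\pr_{r^\star}R|^2+(\mathrm{Re}\,V)|R|^2\big)dr^\star\\
&=\int_{-\infty}^0\Big(R_0^2\,|\pr_{r^\star}(R/R_0)|^2+\frac{\Delta\,W}{(r^2+a^2)^2}|R|^2\Big)dr^\star>0.\qedhere
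\end{align*}
\end{proof}

\section{The kernel of the canonical energy}\label{sec:kernel}
Let $\overline{\ZZ_0}$ be the completion of $\ZZ_0$ for the norm~\eqref{eq:norm}. Its elements solve the linearised constraints in the interior of $\Sigma$, in the sense of distributions. We prove the following.
\begin{proposition}\label{prop:kernel}
Assume~\eqref{eq:HR}. If $u\in\overline{\ZZ_0}$ and $\EE(u,u')=0$ for all $u'\in\ZZ_0$, then $u=0$.
\end{proposition}

\subsection{The stationary perturbation}
Let $U$ be any smooth perturbation compactly supported away from $B$. Solving the two Dirichlet problems~\eqref{eq:elliptic}, we find $U'=(0,f',\DD Y')$ such that
\begin{align*}
D\Phi(U')=D\Phi(U),\qquad f'|_B=0,\qquad\|U'\|\les\|D\Phi(U)\|_{H^{-1}}.
\end{align*}
Then $U-U'$ solves the linearised constraints and has $\dot A=0$. By Lemma~\ref{lem:gauge} it differs from an element of $\ZZ_0$ by a term which is $\EE$-orthogonal to $\ZZ$. Approximating $u$ by elements of $\ZZ_0$, we get
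\begin{align*}
|\EE(u,U)|=|\EE(u,U')|\les\|u\|\,\|D\Phi(U)\|_{H^{-1}}.
\end{align*}
By duality there is a pair $(\dot N,\dot X)$, in $H^1$ with weight $(1+N)^{-1}$, such that
\begin{align}\label{eq:multiplier}
2\EE(u,U)+\int_\Sigma(\dot N,\dot X)\cdot D\Phi(U)=0\quad\text{for all such }U,\qquad(\dot N,\dot X)|_B=0.
\end{align}
These are the linearised ADM evolution equations with vanishing time derivative. So $u,\dot N,\dot X$ define a $\KK$-invariant distributional solution $\dot g$ of the linearised Einstein equations on the open exterior. Its orthonormal components are in $H^1$ near infinity.

\subsection{Expansion at infinity}
In Fefferman-Graham coordinates, $g=z^{-2}(dz^2+g_z)$, where $g_z=g_0+z^2g_2+z^3g_3+\dots$ is analytic and $g_0=-dt^2+g_{\mathbb{S}^2}$. The coefficient $g_3$ is the stress tensor of a rigidly rotating conformal fluid~\cite{BLLM08}:
\begin{align}\label{eq:fluid}
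g_3=\mathrm{const}\cdot|\beta|^{-3}\big(3\mathbf{u}\otimes\mathbf{u}+g_0\big),\qquad\mathbf{u}:=\beta/|\beta|,\qquad\beta:=M^{-1/3}(\pr_t+a\pr_\varphi).
\end{align}
We regard $\KK$-invariant tensors as functions of $z$ with values in distributions on $\mathbb{S}^2$. We write $\mathcal{O}(z^s)$ for those with $\int_0z^{-2s-1}\|\cdot\|^2dz<\infty$ in some Sobolev space. The components of $z^2\dot g$ and their first derivatives along $z\pr$ are $\mathcal{O}(z^{3/2})$ in $L^2(\mathbb{S}^2)$.

Define a vector field $\eta$ by
\begin{align}\label{eq:eta}
\eta^z:=-\frac z2\int_0^zz'\dot g_{zz}\,dz',\qquad\eta^\alpha:=-\int_0^zg_{z'}^{\alpha\beta}\big(z'^2\dot g_{z\beta}+\pr_\beta\eta^z\big)dz'.
\end{align}
By Hardy's inequality, its orthonormal components are in $L^2$. The tensor $\bar h:=z^2(\dot g+\LL_\eta g)$ is tangential. With $D:=z\pr_z$, both $\bar h$ and $D\bar h$ are $\mathcal{O}(z^{3/2})$.

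We linearise the Einstein equations in this gauge~\cite{dHSS01}. The tangential equations have indicial operator $D(D-3)$ on the trace-free part $\bar h^\circ$ and $D(D-6)$ on the trace. The $zz$ equation has indicial operator $D(D-2)$ on the trace. Subtracting the two trace equations, we obtain
\begin{align}\label{eq:fuchs}
D(D-3)\bar h^\circ=z^2\big(\mathcal{P}_1\bar h+\mathcal{Q}_1D\bar h\big),\qquad D\tr\bar h=z^2\big(\mathcal{P}_2\bar h+\mathcal{Q}_2D\bar h\big).
\end{align}
The $\mathcal{P}_i$ and $\mathcal{Q}_i$ are tangential operators of order two and zero, with analytic coefficients. Integrating~\eqref{eq:fuchs} repeatedly gives
\begin{align}\label{eq:expansion}
\bar h=z^3\bar h_3+O(z^5),\qquad\tr\bar h_3=0,
\end{align}
with values in distributions, and the expansion can be differentiated. The Codazzi equations give $\dv\bar h_3=0$.

\begin{lemma}\label{lem:UC}
If $\bar h_3=0$, then $\eta$ extends to a $\KK$-invariant vector field on the open exterior such that $\dot g=-\LL_\eta g$.
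\end{lemma}
\begin{proof}
We first use the Fuchsian version of Holmgren's argument~\cite{BG73}. By~\eqref{eq:fuchs}, $\bar h=O(z^\infty)$. Let $\|\cdot\|_s$ be the norm dual to the supremum norm on a complex $s$-neighbourhood of $\mathbb{S}^2$, with $s\leq s_0$. Suppose that $\|\bar h\|_s+l^{-1}\|D\bar h\|_s\leq C_0z^l$ with $l\geq6$. Then~\eqref{eq:fuchs} and Cauchy's estimates give
\begin{align*}
\|\bar h^\circ\|_{s+\delta}+l^{-1}\|D\bar h^\circ\|_{s+\delta}\les C_0\frac{\delta^{-2}+l}{l^2}z^{l+2}.
\end{align*}
The trace obeys the same bound, by the second-order equation $D(D-2)\tr\bar h=z^2(\mathcal{P}_3\bar h+\mathcal{Q}_3D\bar h)$. We iterate $n$ times from $s=s_0/2$ with $\delta=s_0/2n$. This gives $\|\bar h\|_{s_0}\les(Cz^2)^n$, so $\bar h=0$ for small $z$.

Suppose now that $\dot g=-\LL_\eta g$ on $\{r>r_1\}$ with $r_1>r_+$. Take a hypersurface $\{r=r_2\}$, with $r_2>r_1$ close to $r_1$, and a Gaussian collar around it. We may cut $\eta$ off on the inner side and modify it, by solving transport equations, so that $\dot g+\LL_\eta g$ is tangential in the collar. This tensor vanishes on the outer side, and solves an analytic system for which the leaves of the collar are non-characteristic. The leaves are compact modulo $\KK$, so by Holmgren's theorem it vanishes in the whole collar. The width of the collar is uniform as $r_2\to r_1$. Hence $\eta$ extends past $r_1$, and so to $\{r>r_+\}$.
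\end{proof}

\subsection{Vanishing of the Teukolsky quantities}
\begin{lemma}\label{lem:psi}
We have $\dot\Psi_0=\dot\Psi_4=0$.
\end{lemma}
\begin{proof}
\emph{At the horizon.} Carter's frame is a smooth boost of a frame adapted to $\Sigma$. By the Gauss-Codazzi equations, $\alt^{[\pm2]}$ has the form $\nabla*\nabla\dot\gamma+\nabla*\dot\varpi$ plus lower order terms, with coefficients smooth up to $B$. We test it against an angular eigenfunction times a bump function of $\sqrt{r-r_+}/\delta$. The result is bounded by
\begin{align*}
\delta^{-1}\int_{\rho\simeq\delta}\big(|\nabla\dot\gamma|+|\dot\gamma|+|\dot\varpi|\big)=o(\delta^{-1}),
\end{align*}
by Cauchy-Schwarz and~\eqref{eq:norm}. A solution behaving like $(r-r_+)^{-1}$ would give a non-zero multiple of $\delta^{-1}$. So $R^{[\pm2]}=A_\pm R$, where $R$ is the solution which vanishes at $r_+$.

\emph{At infinity.} Up to relative order $z^3$ the background is anti-de Sitter space, whose conformal metric is even in $z$. The reflection $z\mapsto-z$ acts by $r\mapsto-r$ and $\zeta\mapsto-\bar\zeta$. It changes the sign of $(r^2+a^2)^{1/2}=r(1+a^2/r^2)^{1/2}$, and it exchanges the two principal null directions. By~\eqref{eq:expansion}, the linearised Weyl tensor is odd up to relative order $z^2$. This yields the conformal boundary conditions of~\cite{GH23,Gra25},
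\begin{align*}
R^{[+2]}=\overline{R^{[-2]}},\qquad\pr_{r^\star}R^{[+2]}=-\overline{\pr_{r^\star}R^{[-2]}}\qquad\text{at }r^\star=0.
\end{align*}
They imply $|A_+|=|A_-|$ and then $|A_+|^2\pr_{r^\star}|R|^2(0)=0$. By Proposition~\ref{prop:teuk}, $A_\pm=0$ for every mode.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:kernel}}
We first identify $\dot g$. For $\Lambda=0$ this is the subject of a theorem of Wald~\cite{Wal73}. Here the conformal boundary gives a direct argument. The next paragraph is understood to first order in $\eps$, so that all equations are linear in the distribution $\dot g$.

Since $\Psi_2\neq0$, null rotations of order $\eps$ remove $\Psi_1$ and $\Psi_3$. By Lemma~\ref{lem:psi}, $g+\eps\dot g$ is then of type D. The Bianchi identity containing the product of $\Psi_2$ with the shear shows that its principal null directions are shear-free. In the gauge~\eqref{eq:expansion}, the rescaled Weyl tensor, and hence these directions, are $C^1$ in $z$ up to $z=0$. At $z=0$ the rescaled Weyl tensor is invariant under the reflection and is determined by $g_3+\eps\bar h_3$. So the principal directions are $\mathbf{u}_\eps\pm\pr_z$, and $g_3+\eps\bar h_3$ has the perfect fluid form~\eqref{eq:fluid} for some $\beta+\eps\dot\beta$, with a shear-free velocity $\mathbf{u}_\eps$. Put $\theta:=|\beta+\eps\dot\beta|^{-1}$. The vanishing of the divergence reads
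\begin{align*}
\nabla\log\theta=-\nabla_{\mathbf{u}_\eps}\mathbf{u}_\eps+\tfrac12(\dv\mathbf{u}_\eps)\mathbf{u}_\eps.
\end{align*}
Together with the vanishing of the shear, this says that $\mathbf{u}_\eps/\theta$ is conformal Killing.

Thus $\dot\beta$ is a conformal Killing field of $\mathbb{R}\times\mathbb{S}^2$ which commutes with $\KK$. On $\mathfrak{so}(3,2)$, the eigenvalues of $\mathrm{ad}_\KK$ are $0$ (twice), $\pm i\Omega$, $\pm i$ and $\pm i(1\pm\Omega)$. By~\eqref{eq:HR}, $\dot\beta$ is a combination of $\pr_t$ and $\pr_\varphi$, or of $\pr_t$ and a rotation about some axis if $a=0$. By~\eqref{eq:fluid}, $\bar h_3$ is therefore the coefficient of a $\KK$-invariant linearised Kerr-adS solution $\dot g_0$. Applying Lemma~\ref{lem:UC} to the difference and renaming the vector field, we get
\begin{align*}
\dot g-\dot g_0=\LL_\eta g,\qquad[\KK,\eta]=0,\qquad\eta=\psi n+Y\ \text{on }\Sigma,
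\end{align*}
with $\psi,Y\in L^2$ near infinity. The data $u_0$ of $\dot g_0$ are smooth up to $B$ and maximal. On $B$, the lapse of $\KK$ has variation $\dot N_0=0$, and its shift has variation $\dot X_0=-\dot\Omega\pr_\varphi$ (about the relevant axis).

It remains to control $\eta$ at $B$. We have $u-u_0=G(\psi,Y)$. Prolonging this equation, we see that $\mathbf{Y}:=(\psi,Y,\nabla\psi,\nabla Y)$ satisfies $|\nabla\mathbf{Y}|\les|\mathbf{Y}|+\mathsf{F}$ near $B$, with $\int\rho\,\mathsf{F}^2<\infty$. By Gr\"onwall's lemma, the $L^2$ norm of $\mathbf{Y}$ on the level sets of $\rho$ is $O(|\log\rho|^{1/2})$. In particular $(\psi,Y)$ is $H^1$ up to $B$. Since $\eta$ commutes with $\KK$,
\begin{align*}
\dot N-\dot N_0=Y(N)-X(\psi),\qquad\dot X-\dot X_0=[Y,X]+\psi\nabla N-N\nabla\psi.
\end{align*}
We let $\rho\to0$ and use~\eqref{eq:nearB} and~\eqref{eq:multiplier}. This gives $Y\cdot\nu=0$ and $\dot\Omega\pr_\varphi=\kappa\psi\nu$ on $B$. Hence $\psi|_B=0$ and $\dot\Omega=0$.

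Both $u$ and $u_0$ are maximal, so $L\psi=0$ and $\psi=0$. The variation of the area of the level sets of $\rho$ under $\LL_Y\gamma$ tends to $0$ with $\rho$. For $u$ it tends to $\dot A(u)$, because $\dv h=0$ and $f\in H^1$. Thus $\dot A(u_0)=\dot A(u)=0$. As $(A,\Omega)$ are coordinates, $\dot g_0=0$.

We are left with $h=\DD Y$, where $Y$ is tangent to $B$ and $h$ is a limit of TT tensors. Integrating by parts, with a cut-off at infinity, gives $\int|h|^2=2\int h\cdot\nabla Y=0$. So $Y$ is a conformal Killing field in $L^2$. Hence $Y=0$ and $u=0$.\qed

\section{The non-rotating case}\label{sec:schw}
\begin{proposition}\label{prop:schw}
If $a=0$, then $\EE\geq0$ on $\ZZ_0$.
\end{proposition}
\begin{proof}
Here $k=0$ and $X=0$, so $p$ decouples and contributes $\int N|p|^2$. We take $p=0$. By density and rotational invariance, we may assume that $h$ is smooth and lies in a single spherical harmonic sector $\ell$. Let $\gamma_\eps$ be the curve of Lemma~\ref{lem:correct}, with $\Scal=-6$ and $B$ minimal. Since $\dot A=0$,
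\begin{align}\label{eq:second}
\EE(u)=16\pi\,[\eps^2]\big(E-\mathsf{E}(A,0)\big),
\end{align}
where $[\eps^2]$ denotes the Taylor coefficient.

\emph{The case $\ell\leq1$.} The restriction of $h$ to each sphere is a pure trace. So $\dv h=0$ is a first order ODE for $(w,v)$, and $h$ is determined by $w|_B$. For $\ell=0$ the space is spanned by $u_A$, and $\dot A=0$ forces $u=0$. For $\ell=1$ it has dimension at most three. It is spanned by the variations obtained by composing the chart at infinity with a hyperbolic boost, because these change the three momenta. Along such a curve $E=M\cosh\eps$ and $A$ is constant, so $\EE\geq0$.

\emph{The case $\ell\geq2$.} We use the Hawking mass on a foliation of constant mean curvature, as in~\cite{Amb15}, but we need this foliation only to first order. The Jacobi operator of the sphere of radius $r$ is $\JJ_r=-\Delta_S-2/r^2+6M/r^3$, which is at least $4/r^2$ in our sector. Displace each sphere normally by $\eps\xi$, where $\xi:=-\JJ_r^{-1}\dot H$. Then $\xi|_B=0$ and $\xi=O(r^{2-\tau})$, and on the new leaves $S$ the mean curvature $H$ is constant up to $O(\eps^2)$.

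Let $\mathsf{n}=1+\eps\dot{\mathsf{n}}+\dots$ be the lapse of this foliation. Let $\mathsf{K}$ be the Gauss curvature and $\chi^\circ$ the trace-free second fundamental form of the leaves. The linearised Gauss and Riccati equations give $\dot{\mathsf{K}}=-\JJ_r\dot{\mathsf{n}}$. Consider the Hawking mass
\begin{align*}
\mathsf{m}:=(16\pi)^{-3/2}|S|^{1/2}\Big(16\pi-\int_S(H^2-4)\Big).
\end{align*}
With a bar denoting the mean over $S$, it satisfies
\begin{align*}
\frac{d\mathsf{m}}{d\rho}=\frac{|S|^{1/2}}{(16\pi)^{3/2}}\int_S\Big(H\mathsf{n}|\chi^\circ|^2-2\nabla H\cdot\nabla\mathsf{n}-\big(H\mathsf{n}-\overline{H\mathsf{n}}\big)\big(2\mathsf{K}-\tfrac12(H^2-4)\big)\Big).
\end{align*}
The $\eps^2$ coefficient of the integral is $H\int_S\big(|\dot\chi^\circ|^2+2\dot{\mathsf{n}}\,\JJ_r\dot{\mathsf{n}}\big)\geq0$. On $B$ we have $\mathsf{m}=\mathsf{E}(A,0)$.

Let $r_S$ be the area radius of $S$. The Gauss equation gives
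\begin{align*}
\mathsf{m}=-\frac{r_S}{8\pi}\int_S(\Ric+2\gamma_\eps)(\nu,\nu)-\frac{r_S}{16\pi}\int_S|\chi^\circ|^2,
\end{align*}
and $[\eps^2]$ of the last term is non-positive. By~\cite{Her16}, $E$ is the limit of
\begin{align*}
-\frac1{8\pi}\int_S(\Ric+2\gamma_\eps)\big(\nabla\sqrt{1+y^2},\nu\big).
\end{align*}
The error at radius $r$ is $O(r^{3-2\tau})$, by the divergence theorem. Replacing $\nabla\sqrt{1+y^2}$ by $r_S\nu$ costs $O(r^2\cdot r^{-\tau}\cdot r^{3-\tau})$, which tends to $0$ since $\tau>5/2$. These bounds also hold for the $\eps$-derivatives. Hence $[\eps^2]\mathsf{E}(A,0)\leq[\eps^2]E$, and we conclude by~\eqref{eq:second}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:conclusion}
\subsection{The continuity argument: proof of Theorem~\ref{thm:coercive}}
Let $b$ satisfy~\eqref{eq:HR} and suppose that $\cc(b)=0$. Take $u_n\in\ZZ_0$ with $\|u_n\|=1$ and $\EE(u_n)\to0$, converging weakly to some $u\in\overline{\ZZ_0}$. As $\EE\geq0$ on $\ZZ_0$, the Cauchy-Schwarz inequality gives $\EE(u,u')=0$ for all $u'\in\ZZ_0$. By Proposition~\ref{prop:kernel}, $u=0$. This contradicts Proposition~\ref{prop:garding}.

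So the continuous function $\cc$ does not vanish on the connected set~\eqref{eq:HR}. It is non-negative at $a=0$ by Proposition~\ref{prop:schw}. Hence it is positive everywhere on that set.\qed

\subsection{Linear boundedness: proof of Corollary~\ref{cor:bounded}}
The variations of the two null expansions of $B$ under null displacements are given by elliptic operators whose symmetric part is $\JJ$. They are therefore invertible. As in~\cite{HW13}, a gauge transformation then makes the linearised mean curvature vector of $B$ vanish, so that $\dot H=0$ on every slice. We subtract a linearised Kerr-adS solution with $\dot\Omega=0$ to achieve $\dot A=0$.

We identify the slices by the flow of $\KK$. The data $U(t)$ then satisfy
\begin{align*}
\pr_tU=\mathcal{A}U+G(\dot N,\dot X),
\end{align*}
where $\mathcal{A}$ is the linearisation of $G(N,X)$ with respect to the data. Here $\dot N|_B=0$, because $\KK$ vanishes on $B$. By Lemma~\ref{lem:gauge}, the last term is $\EE$-orthogonal to $U$.

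For every compactly supported change of the data, $D\HH(G(N,X))=0$. Indeed, the integrand in~\eqref{eq:noether} is then a divergence, and all boundary terms carry a factor $N$ or $X$. Expanding this identity to second order gives $\EE(U,\mathcal{A}U)=0$, which extends to our data by density. So $\EE(U(t))$ is constant.

Let $u(t)\in\ZZ_0$ be given by Lemma~\ref{lem:gauge}. That lemma also gives $\EE(u(t))=\EE(U(t))$. Hence
\begin{align*}
\cc\|u(t)\|^2\leq\EE(u(t))=\EE(u(0))\les\|u(0)\|^2.\tag*{\qed}
\end{align*}

\subsection{The non-linear estimates: proof of Theorem~\ref{thm:main}}
\paragraph{Below the threshold.}
By~\eqref{eq:close} and the constraints, $(A,J)$ is within $O(\delta)$ of its background value. We replace the background by the Kerr-adS solution with exactly these $(A,J)$. For small $\delta$ it satisfies~\eqref{eq:HR}, with a uniform constant $\cc$ by Proposition~\ref{prop:garding}.

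We pull the data back by $\exp(Y)$, with $Y\in C^{3,\alpha}_\tau$ tangent to $B$, and write them as
\begin{align*}
\big(e^f(\gamma+h),\ e^{-f}(\varpi+p)\big),\qquad\tr h=0.
\end{align*}
The condition that $h$ be TT is a $C^1$ equation for $Y$, whose linearisation is the sliding problem. By the implicit function theorem we can impose it. Then $h,f$ are $O(\delta)$ in $C^{2,\alpha}_\tau$ and $p$ is $O(\delta)$ in $C^{1,\alpha}_\tau$. The quantities $E,J,A$ are unchanged. We set
\begin{align*}
u:=(h,f,p),\qquad I:=\int_\Sigma N\mu,\qquad\mathsf{G}:=|\nabla h|^2+|\nabla f|^2+|p|^2+\mu\les\delta.
\end{align*}

We estimate the errors in~\eqref{eq:constraints}. In~\eqref{eq:max} the error is $h\cdot p$, which is $O(\delta\|u\|)$ in $L^2$. In the other two equations it is pointwise $O(\delta|h|+\delta|f|+\mathsf{G})$. Away from $B$, the squared $L^2$ norm of $\mathsf{G}$ is $O(\delta\int N\mathsf{G})$. Near $B$ we use, on each normal line,
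\begin{align*}
\Big(\int\mathsf{G}\,d\rho\Big)^2\leq2\sup\mathsf{G}\int\rho\,\mathsf{G}\,d\rho,
\end{align*}
and the embedding $H^1\subset L^2(B;L^\infty_\rho)$. Together these give
\begin{align*}
\|\mathsf{G}\|_{(H^1)'}^2\les\delta\big(\|u\|^2+I\big).
\end{align*}
The minimality of $B$ reads $\pr_\nu f=\mathsf{b}$, where $\mathsf{b}$ is a smooth expression in $h,\nabla h,\nabla f$ with $|\mathsf{b}|\les\delta|h|$ and $|\nabla\mathsf{b}|\les\delta|h|+\mathsf{G}$. Writing $\int_B\psi\mathsf{b}=-\int\pr_\rho(\chi\psi\mathsf{b})$ for a cut-off $\chi$ shows that it obeys the same bound. Since $A$ equals its background value,
\begin{align*}
|\dot A(u)|\les\int_B\big(|h|^2+f^2\big)\les\delta\|u\|.
\end{align*}
By Lemma~\ref{lem:correct}, there is $u'\in\ZZ_0$ with $\|u-u'\|^2\les\delta(\|u\|^2+I)$. Theorem~\ref{thm:coercive} and the continuity of $\EE$ give, for small $\delta$,
\begin{align}\label{eq:lower}
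\EE(u)\geq\tfrac{\cc}{2}\|u\|^2-C\delta I.
\end{align}

We now expand $\HH$. The terms of order at least three in the bulk are bounded by
\begin{align*}
C\delta N\big(|\nabla h|^2+|\nabla f|^2+|p|^2+|h|^2+f^2\big).
\end{align*}
Those in the area are bounded by
\begin{align*}
C\int_B(|h|+|f|)^3\les\delta\big(\|h\|_{L^2}^2+\|f\|_{L^2}^2\big)\les\delta\|u\|^2.
\end{align*}
The quadratic flux terms at infinity vanish since $\tau>3/2$. Therefore
\begin{align*}
16\pi\big(E-\mathsf{E}(A,J)\big)=\EE(u)+16\pi\int_\Sigma\big(N\mu+j(X)\big)+O\big(\delta\|u\|^2\big).
\end{align*}
By~\eqref{eq:timelike} and $\mu\geq|j|$, the integral is at least a positive multiple of $I$. With~\eqref{eq:lower} we conclude that, for small $\delta$ and some $c=c(M,a)>0$,
\begin{align}\label{eq:quantitative}
E-\mathsf{E}(A,J)\geq c\Big(\|u\|^2+\int_\Sigma N\mu\Big).
\end{align}
This proves~\eqref{eq:Penrose} and its rigidity.

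\paragraph{At and above the threshold.}
Every neighbourhood of a solution with $|\Omega|=1$ contains solutions with $|\Omega|>1$. So we may assume $|\Omega|>1$. Then $|X|>N$ on an open set near the equator at large $r$, and we follow~\cite{GHIW16}.

Let $\chi\neq0$ be a cut-off supported in that set, invariant under $\pr_\varphi$ and the equatorial reflection. Let $\mathsf{e}:=e_r\otimes e_r-e_\vartheta\otimes e_\vartheta$, where $e_r,e_\vartheta$ are the unit coordinate directions. For a large integer $m$, put
\begin{align*}
h:=m^{-1}\chi\cos(m\varphi)\,\mathsf{e},\qquad p:=\tfrac12\operatorname{sgn}(X^\varphi)\,|d\varphi|\,\chi\sin(m\varphi)\,\mathsf{e}.
\end{align*}
Then $\dv h\to0$ in $L^2$ as $m\to\infty$, and the errors in~\eqref{eq:constraints} tend to $0$ in the norms of Lemma~\ref{lem:correct}. After a sliding problem and that lemma, we obtain $u_m\in\ZZ_0$ with the same angular dependence. By~\eqref{eq:formula},
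\begin{align*}
\EE(u_m)\longrightarrow\frac12\int_\Sigma\big(N-|X|\big)|d\varphi|^2\chi^2<0.
\end{align*}
Fix $m\geq2$ with $\EE(u_m)<0$, and consider the curve of vacuum data given by Lemma~\ref{lem:correct}. The first variations of $A$ and $J$ vanish by the dependence on $\varphi$. Since $\pr_J\mathsf{E}=\Omega$ and $8\pi\pr_A\mathsf{E}=\kappa$,
\begin{align*}
16\pi\big(E-\mathsf{E}(A,J)\big)=\eps^2\EE(u_m)+o(\eps^2)<0
\end{align*}
for small $\eps\neq0$. These data are invariant under the rotation of angle $2\pi/m$ and under the equatorial reflection, so their other charges vanish. The proof of Theorem~\ref{thm:main} is complete.\qed

\end{document}
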